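\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sal}{\mathcal{S}}
\newcommand{\Dav}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Aspherical $4$-manifolds which dominate one another]
{A family of aspherical $4$-manifolds\\ which dominate one another}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K40, 20F65, 55M25}

\begin{abstract}
We construct closed aspherical smooth $4$-manifolds $M_k$, $k=1,2,3,\dots$, with pairwise non-isomorphic fundamental groups, such that for all $k$ and $l$ there is a degree one map $M_k\to M_l$ which is not injective on fundamental groups. Consequently, in every dimension $n\ge 4$, degree one domination is not a partial order on the homotopy types of closed aspherical $n$-manifolds, and Hopf's problem on degree one self-maps has a negative answer for such manifolds. The bound $n\ge4$ is sharp.
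\end{abstract}

\maketitle

\section{Introduction}

A group is {\it Hopfian} if it is not isomorphic to a proper quotient of itself. The name comes from a problem about manifolds. Let us say that a closed oriented $n$-manifold $M$ {\it dominates} another one, $M'$, if there is a map $M\to M'$ of degree one. Such a map is surjective on fundamental groups. Hopf asked whether every self-map of degree one is a homotopy equivalence (see \cite[Problem~5.26]{Kirby}). An affirmative answer would imply that two manifolds which dominate each other are homotopy equivalent, so that domination would order manifolds by their complexity.

The answer is affirmative for every aspherical manifold with Hopfian fundamental group. By Mal'cev's theorem~\cite{Mal}, this covers all aspherical manifolds with residually finite fundamental group, and hence those of dimension at most three, by \cite{Hempel} and geometrization. Hyperbolic groups need not be residually finite, according to the recent preprint \cite{OpenAI}, but the torsion-free ones are Hopfian by Sela's theorem~\cite{Sela}. In dimension at most four, Hausmann~\cite{Haus} showed that the Hopf property of the fundamental group suffices even without asphericity. Neofytidis~\cite{Ne1} treated circle bundles over aspherical manifolds with hyperbolic fundamental groups. He asked whether every self-map of non-zero degree of a closed aspherical manifold is a homotopy equivalence or is homotopic to a covering. He noted in \cite{Ne2} that no closed aspherical manifold with non-Hopfian fundamental group was known.

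For abstract groups, the corresponding questions were settled long ago by Neumann~\cite{Neum1,Neum2}, Higman~\cite{Higman}, and Baumslag and Solitar~\cite{BS}. Our starting point is the family of non-Hopfian groups which Lee and Sakuma~\cite{LS} built from $2$-bridge link groups. Each of their groups has an infinite sequence of relators, and an endomorphism moves every relator one step along this sequence. A non-trivial element lying one step before the first relator is then killed. In this paper we realize a shift of this kind on a smooth $4$-manifold, with knot groups in the role of the relators. Section~\ref{sec:proof} contains the proof of the resulting theorem.

\begin{theorem}\label{thm:main}
There are closed connected oriented aspherical smooth $4$-manifolds $M_1,M_2,M_3,\dots$ with the following properties.
\begin{enumerate}
\item For all $k,l\ge1$, including $k=l$, there is a map $M_k\to M_l$ of degree one which is not injective on fundamental groups.
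\item The groups $\pi_1(M_k)$ are pairwise non-isomorphic.
\item Every $M_k$ has positive simplicial volume.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) Taking $k=l$, we see that each $M_k$ is a counterexample to Hopf's problem and to \cite[Problem~1.2]{Ne1}, and that $\pi_1(M_k)$ is a finitely presented non-Hopfian Poincar\'e duality group. The case $k\ne l$ says more: the homotopy type of a closed aspherical manifold is not determined, even up to finitely many possibilities, by the manifolds which it dominates and by those which dominate it.

(2) Property (3) shows that the Hopfian hypothesis cannot be dropped from \cite[Theorem~1.8]{Ne2}.
\end{remark}

Products with tori give the general form of the result.

\begin{theorem}\label{thm:general}
For every $n\ge4$, there are closed connected oriented aspherical smooth $n$-manifolds $M_1,M_2,M_3,\dots$ having properties {\rm (1)} and {\rm (2)} of Theorem~\ref{thm:main}.
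\end{theorem}

For $n\le3$, residual finiteness forces degree one maps $M\to M'$ and $M'\to M$ to induce isomorphisms of fundamental groups. So the range of dimensions is optimal.

The reflection trick of Davis~\cite{Davis1} makes any group with a finite classifying space a retract of a closed aspherical manifold group. It does not carry endomorphisms along, because it depends on a triangulation of a boundary. The main task is therefore to produce maps which are the identity on the boundary. We construct a compact $4$-manifold $W$ and a homeomorphism $\alpha$ which shifts an infinite chain of knot groups in $\pi_1(W)$. On $\partial W$, the map $\alpha$ is supported on thickened tori, which disappear after doubling. Exchanging one slice disc exterior for another abelianizes one knot group and kills all the later ones, and the manifold remains aspherical. A second exchange, made $k$ steps earlier, leaves a mark from which $k$ can be recovered.

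Several ingredients are borrowed. The homotopy type of $W$ is a twisted version of the level sets of Bestvina and Brady~\cite{BB}. The untwisted shift, and the independence of the relations which it permutes, appear in Leary's groups $G_L(S)$~\cite{Leary}. Our thickening follows the gluing method of Davis, Le and Schreve~\cite{DLS}. The reflection trick was applied to different $4$-manifolds with a common boundary in \cite{DHHRS}.

Section~\ref{sec:prelim} collects what we need about trees, reflections and slice discs. Both theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We work with PL manifolds, which suffices because every PL $4$-manifold is smoothable~\cite{Cairns}. For regular neighborhoods and handles we refer to \cite{RS}. We write $I=[0,1]$. Aspherical spaces are connected, actions on trees are without inversions, and the trivial group counts as cyclic.

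\subsection{Graphs of spaces and perfect subgroups}

Consider a connected graph of CW complexes whose vertex and edge spaces are aspherical and whose edge maps are $\pi_1$-injective. Its total space is aspherical, and the vertex spaces are $\pi_1$-injective in it \cite[Theorem~1B.11]{Hatcher}. Its fundamental group acts on the Bass--Serre tree~\cite{Serre}. We use these facts freely.

\begin{definition}
A {\it core} of a group $G$ is a subgroup which is maximal among the non-trivial, perfect, freely indecomposable subgroups of $G$.
\end{definition}

\begin{lemma}\label{lem:core}
Let $G$ act on a tree. Suppose that some homomorphism from $G$ to a residually solvable group is injective on every edge stabilizer. Then the cores of $G$ are exactly the cores of the vertex stabilizers.
\end{lemma}

\begin{proof}
Let $P\le G$ be non-trivial, perfect and freely indecomposable. The homomorphism kills $P$, so $P$ acts with trivial edge stabilizers. Thus $P$ is a free product of a free group and some of its vertex stabilizers. Since $P$ is freely indecomposable and not cyclic, it fixes a vertex $v(P)$, and this vertex is unique. If $P\le P'$ are two such subgroups, then $v(P)=v(P')$. The assertion follows.
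\end{proof}

Right-angled Artin groups and right-angled Coxeter groups are residually solvable. Indeed, graph products preserve the property of being residually a finite $2$-group~\cite{Green}.

\subsection{The reflection trick}

Let $U$ be a compact connected oriented manifold with non-empty boundary. Let $L$ be a flag PL triangulation of $\partial U$ with vertex set $S$. For $s\in S$, let $U_s$ be the closed star of $s$ in the barycentric subdivision of $L$. Put
\[
\Dav(U)=\bigl((\ZZ/2)^S\times U\bigr)/\sim,
\]
where $\sim$ is generated by $(a,x)\sim(a+s,x)$ for $x\in U_s$.

\begin{proposition}[{\cite{Davis1}, \cite[Chapter~11]{Davis2}}]\label{prop:davis}
The space $\Dav(U)$ is a closed connected orientable PL manifold which retracts onto $U=\{0\}\times U$. It is aspherical if $U$ is. There is a homomorphism from $\pi_1(\Dav(U))$ to the right-angled Coxeter group of $L$ whose kernel is a free product of copies of $\pi_1(U)$.
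\end{proposition}

\begin{lemma}\label{lem:davis}
{\rm (1)} The groups $\pi_1(\Dav(U))$ and $\pi_1(U)$ have the same isomorphism types of cores.

{\rm (2)} Suppose that $U$ and $U'$ have the same oriented, triangulated boundary, and that $g:U\to U'$ is the identity on it. Then $\id\times g$ induces a map $\Dav(U)\to\Dav(U')$ of degree one. If $g$ is not $\pi_1$-injective, then neither is this map.
\end{lemma}

\begin{proof}
(1) Every perfect subgroup lies in the kernel described in Proposition~\ref{prop:davis}. Apply Lemma~\ref{lem:core} to this free product.

(2) Since $g$ is the identity on the boundary, the induced map is well defined and $g_*[U,\partial U]=[U',\partial U']$. The fundamental class of $\Dav(U)$ is the signed sum of the copies of $U$, so the degree is one. The last assertion holds because $U$ is a retract of $\Dav(U)$.
\end{proof}

\subsection{A knot and two slice disc exteriors}

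Let $J$ be the stevedore knot, that is, the $2$-bridge knot of slope $2/9$. It is a non-trivial ribbon knot. Let $K$ be its untwisted Whitehead double, a knot of genus one with Alexander polynomial $1$. Denote by $E$ the exterior of $K$, and by $\mu$ and $\ell$ its meridian and preferred longitude.

Since $K$ is non-trivial, $\mu$ and $\ell$ have infinite order in the fundamental group of the aspherical manifold $E$. The curve $\mu$ generates $H_1(E)\cong\ZZ$, while $\ell$ is null-homologous. In particular, no non-trivial power of $\mu$ is conjugate to a power of $\ell$. Also, $E\cup_\mu D^2$ is contractible, since attaching a $2$-handle to $E$ along $\mu$ gives a $3$-ball.

\begin{definition}
A group is {\it rigid} if it is not cyclic and it fixes a vertex whenever it acts on a tree with cyclic edge stabilizers.
\end{definition}

\begin{lemma}\label{lem:rigid}
The group $\pi_1(E)$ is rigid.
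\end{lemma}

\begin{proof}
Otherwise $E$ contains an essential orientable surface with cyclic fundamental group \cite[Proposition~2.3.1]{CS}. As $K$ is non-trivial, this surface is an annulus. Then $K$ is a composite knot, a cable of a non-trivial knot, or a torus knot (see \cite[Chapter~15]{BZ}). Knots of the first two kinds have genus at least two, and non-trivial torus knots have non-trivial Alexander polynomial.
\end{proof}

\begin{lemma}\label{lem:slice}
Put $N=E\times I$. There are a compact orientable $4$-manifold $N'\simeq S^1$ with $\partial N'=\partial N$, and a map $q:N\to N'$ which is the identity on the boundary and induces the abelianization $\pi_1(E)\to\ZZ$.
\end{lemma}

\begin{proof}
We first recall the usual slice disc for $K$. Let $\nu=\Delta_J\times D^2$ be a tubular neighborhood in $B^4$ of a smooth slice disc $\Delta_J$ for $J$, and let $X$ be its exterior. The knot $K$ lies in $\partial\Delta_J\times D^2$, and the product framing is the zero framing of $J$. So, in the $3$-sphere $\partial\nu$, the knot $K$ and the core $\eta$ of $\Delta_J\times\partial D^2$ form a Whitehead link. In particular $K$ bounds a standard disc $\Delta$ in the ball $\nu$, with exterior $X'\cong S^1\times B^3$. The curve $\eta$ is null-homotopic in $X'$, because its linking number with $K$ is zero. Hence the exterior of $\Delta$ in $B^4$ is
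\[
X'\cup_{\Delta_J\times\partial D^2}X\ \simeq\ X'\vee(X\cup_\eta D^2)\ \simeq\ S^1\vee B^4\ \simeq\ S^1.
\]

Let $-K$ be the reversed mirror image of $K$, and let $N'$ be the exterior of the slice disc $\Delta\natural(-\Delta)$ for $K\#(-K)$. It is the union of two homotopy circles along a meridional solid torus, so $N'\simeq S^1$. The manifold $N$ is also the exterior of a slice disc for $K\#(-K)$, namely the product of $I$ with a knotted arc in $B^3$. Thus both boundaries are the $0$-surgery on $K\#(-K)$. The restriction maps $H^1(N)\to H^1(\partial N)\leftarrow H^1(N')$ are isomorphisms and $N'$ is a $K(\ZZ,1)$. So the inclusion $\partial N\to N'$ extends to the required map $q$.
\end{proof}

The map $q$ is an instance of Quillen's plus construction, but only the properties just stated will be used.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{A chain of knot exteriors}

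Push $\mu$ and $\ell$ to disjoint curves in the interior of $E$, and triangulate $E$ so that they lie in the $1$-skeleton $E^{(1)}$. Collapsing all tetrahedra leaves a $2$-complex $E'\supset E^{(1)}$. In $S^3\times[-3,2]$, put
\[
A=(E'\times\{0\})\cup(E^{(1)}\times[0,1]),\qquad
B=(E'\times\{-2\})\cup(E^{(1)}\times[-2,-1]),
\]
and $C^\flat=A\cup B\cup(\mu\times[-1,0])$. Both $A$ and $B$ collapse to copies of $E'$, so their regular neighborhoods are homeomorphic to $N$.

Attach $S^1\times D^2\times I$ to $S^3\times\{2\}$ along neighborhoods of $\ell$ and $\mu$, so as to obtain an oriented $4$-manifold $\Omega$. Let $C\subset\operatorname{int}\Omega$ be the union of $C^\flat$ and the annulus
\[
(\ell\times[1,2])\cup(S^1\times\{0\}\times I)\cup(\mu\times[1,2]).
\]
Triangulate $\Omega$ so that $A$, $B$, $C^\flat$ and $C$ are subcomplexes, and subdivide barycentrically. Then $C$ is a finite connected flag $2$-complex in which every simplex lies in a triangle.

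Choose $\chi_0:C\to\RR/\ZZ$ which is affine on simplices, vanishes on $C^\flat$ and on all vertices, and winds once as the last annulus is crossed from $\ell$ to $\mu$. The corresponding infinite cyclic cover $\bar C$ contains lifts $A_i$ and $B_i$ of $A$ and $B$, for $i\in\ZZ$. Up to homotopy, $\bar C$ is a tree of spaces. Its vertex spaces are the $A_i$, the $B_i$, and circles $c_i$, and the circle $c_i$ is joined by an annulus to each of the three curves
\begin{equation}\label{eq:chain}
\ell(A_{i-1}),\qquad \mu(A_i),\qquad \mu(B_i).
\end{equation}

For $k\ge1$, let $Z_k$ be the homotopy pushout of
\[
\bar C\longleftarrow A_0\sqcup B_{-k}\longrightarrow S^1\sqcup S^1,
\]
where the right-hand map induces the abelianization on each component. Put $\Pi_k=\pi_1(Z_k)$.

\begin{lemma}\label{lem:chain}
{\rm (1)} The space $Z_k$ is aspherical. The map $A_{-1}\to Z_k$ is $\pi_1$-injective, whereas $A_i\to Z_k$ and $B_i\to Z_k$ are null-homotopic for $i\ge1$.

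{\rm (2)} The group $\Pi_k$ is non-trivial, perfect and freely indecomposable.

{\rm (3)} If $k\ne l$, then $\Pi_k\not\cong\Pi_l$.
\end{lemma}

\begin{proof}
(1) View $Z_k$ as the above tree of spaces with $A_0$ and $B_{-k}$ replaced by circles. For $i\ge0$, let $Z^{(i)}$ be the part spanned by the vertex spaces of index at most $i$. All edge maps of $Z^{(0)}$ are $\pi_1$-injective. So $Z^{(0)}$ is aspherical and $\pi_1(A_{-1})$ injects into $\pi_1(Z^{(0)})$. The curve $\ell(A_0)$ is null-homotopic in $Z^{(0)}$.

Suppose that $\ell(A_i)$ is null-homotopic in $Z^{(i)}$. Then adding $c_{i+1}$ and $A_{i+1}$ amounts, up to homotopy, to taking a wedge with the contractible space $E\cup_\mu D^2$. The same is true of adding $B_{i+1}$. Hence $Z^{(i)}\to Z^{(i+1)}$ is a homotopy equivalence, and $A_{i+1}$ and $B_{i+1}$ are null-homotopic in $Z^{(i+1)}$. By induction, $Z^{(0)}\to Z_k$ is a homotopy equivalence and (1) holds.

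(2) We have shown that $\Pi_k$ is the fundamental group of the tree of groups given by $Z^{(0)}$. Its vertex groups are the cyclic groups $\langle c_i\rangle$ for $i\le0$, and the knot groups
\[
\pi_1(A_i)\quad(i\le-1),\qquad \pi_1(B_i)\quad(i\le0,\ i\ne-k).
\]
Here the circles replacing $A_0$ and $B_{-k}$ have been absorbed into $c_0$ and $c_{-k}$. The group $H_1(\Pi_k)$ is generated by meridians, each of which equals a longitude by \eqref{eq:chain}. So $\Pi_k$ is perfect.

Let $\Pi_k$ act on a tree with trivial edge stabilizers. By Lemma~\ref{lem:rigid}, each of the listed knot groups fixes a unique vertex. Two of them which contain the same $c_i$ fix the same vertex. Thus they all fix one vertex, and so does $\Pi_k$. This proves (2).

(3) We define a graph $\Gamma_k$ which depends only on the abstract group $\Pi_k$. Its vertices are the conjugacy classes of maximal rigid subgroups. Two distinct classes are adjacent if they have representatives with non-trivial intersection.

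The Bass--Serre tree of the splitting in (2) has cyclic edge stabilizers. So every rigid subgroup fixes a unique vertex, whose stabilizer is conjugate to one of the listed knot groups. By Lemma~\ref{lem:rigid}, the vertices of $\Gamma_k$ correspond bijectively to these knot groups.

Suppose that a non-trivial element fixes a path in the Bass--Serre tree. At a vertex with knot group stabilizer, the path cannot pass from a meridian edge to a longitude edge, since non-trivial powers of $\mu$ and $\ell$ are not conjugate. So the path projects into the star of a single vertex $c_i$. It follows that $\Gamma_k$ is the union of the complete graphs on the sets
\[
\{A_{i-1},A_i,B_i\}\setminus\{A_0,B_{-k}\},\qquad i\le0.
\]
Exactly two edges of $\Gamma_k$ lie in no triangle, namely $A_{-1}B_0$ and $A_{-k-1}A_{-k}$. Their distance is $k-1$, so $\Gamma_k$ determines $k$.
\end{proof}

\subsection{Realizing the shift on a finite complex}

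Let $V$ be the vertex set of $C$. The letters $v$, $e$ and $\sigma$ will denote vertices, edges and triangles of $C$, and $\rho$ will denote an arbitrary simplex. A regular neighborhood of $C$ in $\Omega$ has the usual handle decomposition, with one handle $H_\rho$ of index $\dim\rho$ for each $\rho$. Two handles meet only if one simplex is a face of the other. A subcomplex of $C$ meets only the handles of its own simplices, and their union is a regular neighborhood of it. Put $C_\rho=C\cap H_\rho$. We choose the product structures as follows.
\begin{itemize}
\item The set $C_v$ is the cone on a graph in $\partial H_v$. The other handles meet $H_v$ in a regular neighborhood $\partial_+H_v$ of this graph in $\partial H_v$.
\item We have $(H_e,C_e)=I\times(F_e,\Psi_e)$. Here $F_e$ is a $3$-ball, regarded as the cone on its boundary, and $\Psi_e$ is the cone on points $x_\sigma\in\partial F_e$, one for each $\sigma\supset e$. The $0$-handles meet $H_e$ in $\partial I\times F_e$.
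\item We have $(H_\sigma,C_\sigma)=C_\sigma\times(D^2,0)$, where $C_\sigma$ is a hexagon. Its sides are alternately of the forms $C_v\cap C_\sigma$ and $C_e\cap C_\sigma=I\times\{x_\sigma\}$. Over a side of the first kind, $H_\sigma$ is attached to $H_v$. Over a side of the second kind, it is attached to $H_e$ by $\id_I\times d_{e\sigma}$, where the $d_{e\sigma}:D^2\to\partial F_e$ are disjoint embeddings.
\end{itemize}
Put $D_\rho=\bigcup_{\rho'\supset\rho}C_{\rho'}$. This set collapses to $C_\rho$, so it is contractible. Moreover $D_\rho=\bigcap_{v\in\rho}D_v$.

Use barycentric coordinates to regard $C$ as a subset of $\RR^V$. Choose a PL map $\lambda=(\lambda_v)_{v\in V}:C\to C$ such that $\lambda(C_\rho)\subset\rho$ for all $\rho$, and such that on $C_e$ it is the projection to $I$ followed by an affine homeomorphism onto $e$. It maps every simplex into itself. Hence $\chi=\chi_0\lambda$ is homotopic to $\chi_0$ and vanishes on $C^\flat$, and we may take
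\[
\bar C=\{(x,r)\in C\times\RR \mid \chi(x)=r \bmod 1\},\quad A_i=A\times\{i\},\quad B_i=B\times\{i\}.
\]

Let $\TT_\rho\subset(\RR/\ZZ)^V$ be the coordinate subtorus on the vertices of $\rho$. The union $\Sal=\bigcup_\rho\TT_\rho$ is the Salvetti complex of $C$. The Salvetti complex of a flag complex is aspherical, and its fundamental group is a right-angled Artin group (see \cite{BB}). Write $\varepsilon(z)\in\RR/\ZZ$ for the sum of the coordinates of $z$, and put
\[
T_\rho=\TT_\rho\cap\ker\varepsilon.
\]
This is a torus of dimension $\dim\rho$. For $x\in C_\rho$, the class of $\lambda(x)$ modulo $\ZZ^V$ lies in $T_\rho$. In particular this class is zero on every $C_v$. Define
\[
\hat Y=\bigcup_\rho C_\rho\times\TT_\rho\ \subset\ C\times\Sal,\qquad
Y=\{(x,z)\in\hat Y\mid \varepsilon(z)=\chi(x)\},
\]
together with maps $p:Y\to\Sal$, $\alpha:Y\to Y$ and $j:\bar C\to Y$ given by
\[
p(x,z)=z,\qquad \alpha(x,z)=(x,z+\lambda(x)),\qquad j(x,r)=(x,r\lambda(x)).
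\]
Then $\alpha$ is a homeomorphism of the compact polyhedron $Y$, and
\begin{equation}\label{eq:shift}
\alpha j(x,r)=j(x,r+1).
\end{equation}

The next lemma allows us to alter $\bar C$ without losing control of the resulting space.

\begin{lemma}\label{lem:replace}
Let $\bar C\to Z$ be any map to an aspherical CW complex, and let $Y(Z)$ be the homotopy pushout of $Y\xleftarrow{\,j\,}\bar C\to Z$. Then the following hold.
\begin{enumerate}
\item The space $Y(Z)$ is aspherical, and $Z\to Y(Z)$ is $\pi_1$-injective.
\item The map $p$ extends to $Y(Z)$.
\item The cores of $\pi_1(Y(Z))$ are the conjugates of the cores of $\pi_1(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the infinite cyclic cover
\[
\bar Y=\{(x,z,r)\in\hat Y\times\RR\mid \varepsilon(z)+r=\chi(x)\bmod1\}
\]
of $\hat Y$. It contains $\bar C$ as the subset $z=0$, and $Y$ as the subset $r=0$. The homotopy $(x,z+tr\lambda(x),(1-t)r)$, $t\in I$, deformation retracts $\bar Y$ onto $Y$, and the final retraction restricts to $j$ on $\bar C$. After replacing $Z$ by a mapping cylinder, we may therefore take $Y(Z)=\bar Y\cup_{\bar C}Z$. The coordinate $z$, extended by $0$ on $Z$, gives the extension of $p$ required in (2).

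For $V'\subset V$, let $X_{V'}$ be the union of $Z$ and the set of points of $\bar Y$ with $z_v=0$ for all $v\notin V'$. Thus $X_\emptyset=Z$ and $X_V=Y(Z)$. Fix $v\notin V'$. Let $\rho$ range over the simplices of the link of $v$ whose vertices lie in $V'$, including the empty simplex, for which $\TT_\emptyset=\{0\}$. Put
\[
P=\bigcup_\rho D_{\rho\cup v}\times\TT_\rho\ \subset\ \hat Y,\qquad \Sal'=\bigcup_\rho\TT_\rho,
\]
and let $\bar P$ be the preimage of $P$ in $\bar Y$. A pair $(x,z)$ lies in $\hat Y$ exactly when $x\in D_w$ for every $w$ with $z_w\ne0$. So $X_{V'\cup\{v\}}$ is obtained from $X_{V'}$ by attaching $\bar P\times I$ along its two ends, through the map
\[
((x,z,r),t)\longmapsto(x,z+tv,r-t),
\]
where $v$ is regarded as a basis vector of $\RR^V$.

\medskip
\noindent{\bf Claim.} {\it Each component of $\bar P$ is aspherical, and $p$ is $\pi_1$-injective on it.}

\begin{proof}[Proof of Claim]
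The complex $\Sal'$ is built by attaching cubes $I^\rho$ along their boundaries. In the same order, $P$ is built by attaching $D_{\rho\cup v}\times I^\rho$ along $D_{\rho\cup v}\times\partial I^\rho$. Since $D_{\rho\cup v}$ is contractible, induction shows that the projection $P\to\Sal'$ is a homotopy equivalence. As $C$ is flag, the simplices $\rho$ in question form a full subcomplex of $C$. Hence $\Sal'$ is aspherical, and a coordinate projection retracts $\Sal$ onto $\Sal'$. The claim follows, because $\bar P$ covers $P$.
\end{proof}

Both attaching maps $\bar P\to X_{V'}$ commute with $p$. By the Claim, they are $\pi_1$-injective on each component. So $X_{V'\cup\{v\}}$ is a graph of spaces with the single vertex space $X_{V'}$ and with aspherical edge spaces, and $p_*$ is injective on its edge groups. Assertions (1) and (3) follow by induction on $|V'|$, using Lemma~\ref{lem:core} for (3).
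\end{proof}

\subsection{A four-dimensional thickening}

\begin{lemma}\label{lem:thick}
There is a compact oriented $4$-manifold $W\supset Y$ with the following properties.
\begin{enumerate}
\item The inclusion $Y\to W$ is a homotopy equivalence. In particular, $p$ extends to a map $p:W\to\Sal$.
\item The map $\alpha$ extends to a homeomorphism of $W$. There is an $\alpha$-invariant submanifold $R\subset\partial W$, a disjoint union of copies of $S^1\times S^1\times I$, such that $\alpha$ is the identity on the closure of $\partial W\setminus R$.
\item The map $p$ is $\pi_1$-injective on each component of $R$.
\item The interior of $W$ contains submanifolds $N_A\cong N$ and $N_B\cong N$ which deformation retract to the embedded complexes $j(A_0)$ and $j(B_0)$, respectively. They satisfy $N_A\cap\alpha^i(N_B)=\emptyset$ for all $i\in\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by describing $Y$ in coordinates. For each $\rho$, choose an affine lift $h_\rho:\rho\to\RR$ of $\chi_0$, taking $h_\rho=0$ if $\rho\subset C^\flat$. For $x\in C_\rho$, put
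\[
s_\rho(x)=\bigl(h_\rho(v)\lambda_v(x)\bigr)_{v\in\rho}\in\TT_\rho.
\]
Then $\varepsilon s_\rho=\chi$. So $(x,z)\mapsto(x,z+s_\rho(x))$ embeds $C_\rho\times T_\rho$ in $Y$, and these pieces cover $Y$. The map $s_\rho$ vanishes on $C_v\cap C_\rho$. For $e\subset\sigma$, the difference $h_\sigma|_e-h_e$ is an integer $n_{e\sigma}$, and $s_\sigma-s_e=n_{e\sigma}\lambda$ on $C_e\cap C_\sigma$. Thus, for $x\in C_e\cap C_\sigma$ and $z\in T_e$, the point $(x,z)$ of the piece of $\sigma$ is the point $(x,z+n_{e\sigma}\lambda(x))$ of the piece of $e$.

For each edge $e$, take a convex polygon $\Sigma_e$ and disjoint arcs $a_\sigma\subset\partial\Sigma_e$, one for each $\sigma\supset e$. Identify $x_\sigma$ with an interior point of $a_\sigma$, and $\Psi_e$ with the cone on these points from the center of $\Sigma_e$. Define $4$-dimensional blocks
\[
Q_v=H_v,\qquad Q_e=I\times T_e\times\Sigma_e,\qquad Q_\sigma=C_\sigma\times T_\sigma.
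\]
For $e\subset\sigma$, choose a $T_e$-invariant annular neighborhood $O_{e\sigma}$ of the circle $T_e$ in $T_\sigma$. Choose also a $T_e$-equivariant PL homeomorphism
\[
\kappa_{e\sigma}:O_{e\sigma}\to T_e\times a_\sigma\quad\text{with}\quad \kappa_{e\sigma}(0)=(0,x_\sigma).
\]

\medskip
\noindent{\bf Claim.} {\it For suitable choices of the $\kappa_{e\sigma}$, there are embeddings $(D^2,0)\subset(T_\sigma,0)$ and $F_e\subset T_e\times\Sigma_e$ under which $d_{e\sigma}=\kappa_{e\sigma}|_{D^2}$ and $\Psi_e$ becomes $\{0\}\times\Psi_e$.}

\begin{proof}[Proof of Claim]
Let $b_e\subset T_e$ be an arc with $0$ in its interior. Embed $D^2$ so close to $0\in T_\sigma$ that $\kappa_{e\sigma}(D^2)$ lies in the interior of $b_e\times a_\sigma$ for each of the three edges $e$ of $\sigma$. Now fix $e$, and orient the spheres $\partial F_e$ and $\partial(b_e\times\Sigma_e)$. The maps $\kappa_{e\sigma}d_{e\sigma}^{-1}$ carry disjoint discs in the first sphere to disjoint discs in the second. By composing $\kappa_{e\sigma}$ with a reflection of $a_\sigma$ if necessary, we make all of them preserve orientation. By the disc theorem, they extend to a homeomorphism of the spheres. Coning gives the desired homeomorphism $F_e\to b_e\times\Sigma_e$.
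\end{proof}

We now have $H_\rho\subset Q_\rho$ for every $\rho$. For $e\subset\sigma$, glue $(C_e\cap C_\sigma)\times O_{e\sigma}\subset\partial Q_\sigma$ to $I\times T_e\times a_\sigma\subset\partial Q_e$ by
\begin{equation}\label{eq:glue}
(x,z)\longmapsto\bigl(t,\ \kappa_{e\sigma}(z+n_{e\sigma}\lambda(x))\bigr),\qquad x=(t,x_\sigma).
\end{equation}
The gluing regions are disjoint codimension zero submanifolds of the boundaries, so the result is a $4$-manifold $W'$. At $t=0$ and $t=1$ the term $n_{e\sigma}\lambda(x)$ vanishes in $T_e$, and \eqref{eq:glue} agrees with the original gluing of the handles. Hence the $3$-manifolds $\partial_+H_v$ are disjointly embedded in $\partial W'$. Attach the balls $Q_v$ along them, and call the resulting manifold $W$. The orientations of the handles in $\Omega$ extend over the blocks. They orient $W$, since the translations in \eqref{eq:glue} preserve orientation.

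(1) By the first paragraph, the pieces $C_\rho\times T_\rho\subset Q_\rho$ fit together to form a copy of $Y$. Each piece is a deformation retract of its block. The gluing region $I\times O_{e\sigma}$ deformation retracts to the corresponding gluing region $I\times T_e$ of $Y$, and $\partial_+H_v$ deformation retracts to the base of the cone $C_v$. Applying the gluing lemma for homotopy equivalences, first to $W'$ and then to $W$, proves (1).

(2) Let $\alpha$ be the identity on $Q_v$, and the translation by $\lambda$ in the torus factor on $Q_e$ and on $Q_\sigma$. This makes sense on $Q_e$, since $\lambda|_{C_e}$ depends only on $t\in I$. These maps respect \eqref{eq:glue} by the equivariance of $\kappa_{e\sigma}$. They are the identity on the sets
\begin{equation}\label{eq:fixed}
Q_v,\qquad \partial I\times T_e\times\Sigma_e,\qquad (C_v\cap C_\sigma)\times T_\sigma.
\end{equation}
So they define a homeomorphism of $W$, which extends $\alpha$.

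The closure of the part of $\partial W$ outside the sets \eqref{eq:fixed} has one component $R_e$ for each edge $e$, and $R_e$ is a bundle over $I$. Its fiber is obtained from the torus $T_e\times\partial\Sigma_e$ by replacing each annulus $T_e\times a_\sigma$ with the annulus $T_\sigma\setminus\operatorname{int}O_{e\sigma}$. This fiber is a principal $T_e$-bundle over a circle, hence a torus. Thus $R=\bigcup_eR_e$ satisfies (2).

(3) Write $e=\{v,w\}$, and let $u_\sigma$ be the third vertex of $\sigma\supset e$. The fiber of $R_e$ over $t=0$ lies in $(T_e\times\Sigma_e)\cup\bigcup_\sigma T_\sigma$. This set deformation retracts to $(T_e\times\Psi_e)\cup\bigcup_\sigma T_\sigma\subset Y$, on which $p$ is the torus coordinate. The first homology of the fiber has a basis consisting of a $T_e$-orbit and a curve which crosses each annulus $T_\sigma\setminus\operatorname{int}O_{e\sigma}$ once. Their images in $H_1(\Sal)=\ZZ^V$ are
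\[
w-v\qquad\text{and}\qquad \sum_{\sigma\supset e}\pm(u_\sigma-v)+m(w-v)
\]
for some $m\in\ZZ$. These are linearly independent, because the $u_\sigma$ are distinct and $e$ lies in at least one triangle.

(4) If $\sigma\subset C^\flat$, then $n_{e\sigma}=0$. So the handles $H_\rho$ with $\rho\subset A$ are glued in $W$ exactly as they are in $\Omega$. Their union is a regular neighborhood of $A\times\{0\}=j(A_0)$, homeomorphic to $N$. Remove an open boundary collar from it to obtain $N_A\subset\operatorname{int}W$, and define $N_B$ in the same way. The blocks of simplices of $A$ are disjoint from the blocks of simplices of $B$, and $\alpha$ preserves every block. This gives the last assertion.
\end{proof}

\subsection{The manifolds and the maps}

For $k\ge1$, let $W_k^\circ$ be the complement in $W$ of the interiors of $N_A$ and $\alpha^{-k}(N_B)$. Fill each of the two new boundary components with the manifold $N'$ of Lemma~\ref{lem:slice}. We obtain a compact connected oriented $4$-manifold $W_k$ with $\partial W_k=\partial W$. Let $q_k:W\to W_k$ be the identity on $W_k^\circ$ and the map $q$ on both copies of $N$.

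\begin{lemma}\label{lem:Wk}
The manifold $W_k$ is aspherical. The group $\Pi_k$ embeds in $\pi_1(W_k)$, and its conjugates are the cores of $\pi_1(W_k)$. The map $q_kj$ is $\pi_1$-injective on $A_{-1}$ and null-homotopic on $A_i$ and $B_i$ for $i\ge1$. Finally, there is a map $p_k:W_k\to\Sal$ which is $\pi_1$-injective on each component of $R$.
\end{lemma}

\begin{proof}
The manifold $W_k$ is the pushout of $W\leftarrow N\sqcup N\to N'\sqcup N'$, and the left-hand map is a cofibration. By \eqref{eq:shift} and Lemma~\ref{lem:thick}, the two copies of $N$ deformation retract to $j(A_0)$ and $j(B_{-k})$. So $W_k$ is homotopy equivalent to the homotopy pushout of
\[
Y\xleftarrow{\ j\ }A_0\sqcup B_{-k}\longrightarrow S^1\sqcup S^1.
\]
The left-hand map here factors through $\bar C$. Pasting homotopy pushouts gives $W_k\simeq Y(Z_k)$, and under this equivalence $q_k|_Y$ corresponds to the natural map $Y\to Y(Z_k)$. The first three assertions now follow from Lemmas~\ref{lem:chain} and \ref{lem:replace}. Lemma~\ref{lem:replace}(2) provides $p_k$ with $p_kq_k\simeq p$. Since $q_k$ is the identity on $R$, the last assertion follows from Lemma~\ref{lem:thick}(3).
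\end{proof}

\begin{lemma}\label{lem:maps}
For all $k,l\ge1$, there is a map $g:W_k\to W_l$ which equals $\alpha^{k+1}$ on $\partial W$ and is not $\pi_1$-injective.
\end{lemma}

\begin{proof}
By \eqref{eq:shift}, the homeomorphism $\alpha^{k+1}$ carries $j(A_0)$ to $j(A_{k+1})$ and $j(B_{-k})$ to $j(B_1)$. By Lemma~\ref{lem:Wk}, the map $q_l\alpha^{k+1}$ is therefore null-homotopic on $N_A$ and on $\alpha^{-k}(N_B)$, and hence on their boundaries. So its restriction to $W_k^\circ$ extends over the two copies of $N'$. Let $g$ be such an extension.

Consider the loop $j(\mu(A_{-1}))$ in $W$. Since both copies of $N$ have $2$-dimensional spines, it is homotopic to a loop $\gamma$ in $W_k^\circ$. By Lemma~\ref{lem:Wk}, the loop $\gamma=q_k\gamma$ is essential in $W_k$. On the other hand, $g\gamma=q_l\alpha^{k+1}\gamma$ is homotopic to $q_lj(\mu(A_k))$, which is null-homotopic because $k\ge1$.
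\end{proof}

Let $U_k=W_k\cup_RW_k$ be the double of $W_k$ along $R$, oriented compatibly with the first copy of $W_k$. Its boundary is the double of the closure of $\partial W\setminus R$. This is a non-empty closed oriented $3$-manifold which does not depend on $k$. By a theorem of Przytycki and \'Swi\k{a}tkowski~\cite{PS}, it has a flag triangulation $L$ in which every cycle of length four has a diagonal. Using this $L$ for all $k$, define
\[
M_k=\Dav(U_k).
\]

\begin{lemma}\label{lem:Mk}
The manifold $M_k$ is aspherical. The group $\pi_1(M_k)$ has a core, and all its cores are isomorphic to $\Pi_k$.
\end{lemma}

\begin{proof}
The double $U_k$ is a graph of spaces with two vertex spaces $W_k$, whose edge spaces are the components of $R$. The folding retraction $U_k\to W_k$ followed by $p_k$ is $\pi_1$-injective on each edge space. Hence $U_k$ is aspherical, and Lemma~\ref{lem:core} shows that the cores of $\pi_1(U_k)$ are those of the vertex stabilizers. Now apply Lemma~\ref{lem:Wk}, Proposition~\ref{prop:davis} and Lemma~\ref{lem:davis}(1).
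\end{proof}

\begin{lemma}\label{lem:volume}
The manifold $M_k$ has positive simplicial volume.
\end{lemma}

\begin{proof}
Apply the formula defining $\Dav$ to the cone on $L$. The result is a finite aspherical $4$-complex $P_L$, whose fundamental group has finite index in the right-angled Coxeter group of $L$. By our choice of $L$, this group is hyperbolic \cite[Chapter~12]{Davis2}. The identity of $L$ extends to a map from $U_k$ to the cone, and this induces a map $M_k\to P_L$. The image of $[M_k]$ is the signed sum of the copies of the cone. It is a non-zero cycle of top dimension, so it is non-zero in $H_4(P_L;\RR)$. By Mineyev's theorem~\cite{Mineyev}, every real cohomology class of degree at least two of a hyperbolic group is bounded. Thus some bounded class evaluates non-trivially on $[M_k]$, which proves the lemma.
\end{proof}

Let $g:W_k\to W_l$ be as in Lemma~\ref{lem:maps}. By Lemma~\ref{lem:thick}(2), it preserves $R$, and its double $U_k\to U_l$ is the identity on the boundary. The double is not $\pi_1$-injective, since $W_k$ is a retract of $U_k$. Lemma~\ref{lem:davis}(2) therefore gives property (1) of Theorem~\ref{thm:main}. Property (2) follows from Lemmas~\ref{lem:Mk} and \ref{lem:chain}(3), and property (3) is Lemma~\ref{lem:volume}. Choosing a smooth structure on each $M_k$ finishes the proof of Theorem~\ref{thm:main}. \qed

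\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take the products $M_k\times(S^1)^{n-4}$, and the products of the above maps with the identity. Property (1) is inherited. Every perfect subgroup of $\pi_1(M_k)\times\ZZ^{n-4}$ lies in the first factor. So the cores are unchanged, and property (2) follows as before.
\end{proof}

\end{document}
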